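\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Y}{\mathcal Y}
\newcommand{\m}{\mathbf m}
\newcommand{\PP}{\mathsf P}
\newcommand{\NN}{\mathsf N}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}
\def\acts{\curvearrowright}

\title[Zimmer's conjecture without Property (T)]{The Volume Preserving Zimmer Conjecture for Irreducible Lattices without Property (T)}
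\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be an irreducible lattice in a product $G$ of at least two non-compact simple Lie groups of arbitrary real ranks (e.g., $\SL(2,\Z[\sqrt2])$). We prove that a smooth volume preserving action of $\Gamma$ on a closed connected manifold $M$ is isometric if $\dim(M)$ is less than the dimension of every non-trivial representation of $\operatorname{Lie}(G)$, and also if $M$ is a surface. The main step holds in every dimension: a measurable invariant Riemannian metric gives rise to a smooth one. No factor of $G$ is required to have Property (T).
\end{abstract}
\maketitle

\section{Introduction}

Margulis' superrigidity theorem \cite{Mar} applies to every irreducible lattice $\Gamma$ in a semisimple Lie group $G$ of real rank at least two. It shows that linear representations of $\Gamma$ are bounded in dimensions below $n(G)$, the least dimension of a non-trivial real representation of $\operatorname{Lie}(G)$. Zimmer's conjecture, see \cite{ZimICM,Fis}, predicts that volume preserving actions of $\Gamma$ on closed manifolds are isometric in the same range. It is usually stated for groups all of whose simple factors have rank at least two. In that form it was proved in many cases by Brown, Fisher and Hurtado \cite{BFH,BFH2}, and very recently, for smooth actions, in full by Lee and Miller \cite{LM}. These proofs rest on Property (T) or its strong version, so they do not apply when $G$ has a factor $\SO(k,1)$ or $\operatorname{SU}(k,1)$.

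We remove this restriction. Throughout the paper, $G$ is a connected semisimple Lie group with finite center, with no compact factors and with \emph{at least two simple factors}; $\Gamma\leq G$ is an irreducible lattice, cocompact or not; and smooth means $C^\infty$.

\begin{theorem}\label{main}
Let $\Gamma\acts M$ be a smooth action on a closed connected manifold, preserving a smooth positive volume. If $\dim(M)<n(G)$, then $\Gamma$ preserves a smooth Riemannian metric.
\end{theorem}

Together with \cite{LM}, which covers simple groups, this gives the volume preserving conjecture for smooth actions of all irreducible lattices in rank at least two. When $G$ has a factor $\SL(2,\R)$ we have $n(G)=2$, and the first interesting case lies just outside Theorem \ref{main}. We settle it too.

\begin{theorem}\label{surfaces}
Every smooth area preserving action of $\Gamma$ on a closed connected surface preserves a smooth Riemannian metric.
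\end{theorem}

Both results rely on the following theorem, which has no hypothesis on dimension.

\begin{theorem}\label{metric}
Let $\Gamma\acts M$ be a smooth action on a closed connected manifold. Suppose $\Gamma$ preserves a Borel probability measure $\nu$ and a $\nu$-measurable Riemannian metric. Then $\Gamma$ preserves a smooth Riemannian metric.
\end{theorem}

Theorem \ref{metric} is the main theorem of \cite{LM}, with Property (T) replaced by irreducibility. It also yields that uniform subexponential growth of derivatives implies the existence of an invariant metric, see Corollary \ref{growth}. This is the step of \cite{BFH,BFH2} that uses strong Property (T).

Several earlier results apply to lattices without Property (T). Polterovich \cite{Pol} and Franks and Handel \cite{FH} proved finiteness of area preserving actions of non-uniform lattices on surfaces of positive genus, and the latter authors treated the sphere for lattices containing a Heisenberg group. Their methods need distorted elements, which cocompact lattices do not have. Lee \cite{Lee} proved a superrigidity theorem for Lyapunov exponents, assuming an irreducibility property of the \emph{action}; we make no such assumption. Substitutes for Property (T) in products were developed for other purposes by Shalom \cite{Sha}, by Bader, Gelander and Levit \cite{BGL}, and by Machado and Yifrach \cite{MY}.

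We do not address dimension bounds for actions without invariant volume, and we do not claim that $n(G)$ is the optimal bound for products.

\subsection{Outline of the proof}

Write $G=G_1\times G'$ with $G_1$ simple, and let $X\to G/\Gamma$ be the suspension of the action.

\subsubsection{Case when all Lyapunov exponents vanish}
In Section \ref{gap section} we show that, for \emph{every} smooth action, $\Gamma$ has a spectral gap on the frame bundle. The translates of a derivative of a function along a unipotent subgroup of $G_1$ are almost orthogonal. After averaging over $G'$ they are almost orthogonal on most individual fibers. But the dynamics on frames creates few independent functions on a fiber, so the averages must be small. This is reminiscent of the multiplicity argument of Sarnak and Xue \cite{SX}. In Section \ref{metric section}, an induction on scales turns the gap into an invariant open set on which derivatives are bounded. We prove that this set is closed by the argument with flags of \cite{LM}.

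\subsubsection{Case when some exponent does not vanish}
The difficulty is that $G'$ may fail to be ergodic on $X$. Here we use the main idea of Arosemena Serrato's classification of codimension one actions \cite{AS}. He identifies a strong stable Pesin manifold of a regular element with that of an element on a wall of the Weyl chamber, which gives it extra equivariance. He also compares forward and backward entropy, which forces the directions transverse to the $G$-orbits to compensate for the root groups that do not preserve a measure.

In Section \ref{transverse section} our element on the wall lies in $G'$, and the measures are the $G'$-ergodic components. The first step shows that the ergodic decomposition depends only on certain slow coordinates on stable manifolds. The second shows that a horospherical subgroup of $G_1$ permutes the components through polynomial maps of these coordinates, which bounds $\dim(M)$ from below. Conditioning on ergodic components of singular elements goes back to Katok and Spatzier \cite{KaSp}, and is used for lattice actions by An, Brown and Zhang \cite{ABZ}.

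\subsection{Some examples}

\begin{example}
Irreducibility is needed. A product of two surface groups maps onto $\Z$, so any diffeomorphism generates an action of it.
\end{example}

\begin{example}
If $G_1=\SL(2,\R)$ and $\Lambda\leq G_1$ is a cocompact lattice, then $\Gamma$ acts on the closed $3$-manifold $G_1/\Lambda$, preserving volume and no metric. So the dimension in Theorem \ref{surfaces} is sharp. Some cocompact irreducible lattices of $\SL(2,\R)^2$ have dense image in $\SO(3)$, so the action in that theorem need not be finite.
\end{example}

\section{Preliminaries}

We fix a smooth action $\Gamma\acts M$ on a closed connected Riemannian manifold of dimension $d$. The letters $C,c$ denote positive constants that may change from line to line.

\subsection{Some facts about lattices}

After a finite cover, $G=G_1\times\dots\times G_r$ with $G_i$ simple and $r\geq2$. Put $G'=G_2\times\dots\times G_r$; the factors may be renumbered freely. Fix a Cartan decomposition $G=KAK$ with $K=\prod K_i$ and $A=\prod A_i$. Let $|g|$ be the distance from $eK$ to $gK$ in $G/K$, and let $Y=G/\Gamma$, with its Haar probability measure $m_Y$. We use the following results.

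\begin{enumerate}[label=(L\arabic*)]
\item\label{LMR} The word length of $\gamma\in\Gamma$ is at most $C(|\gamma|+1)$, see \cite{LMR}.
\item\label{KS} No $G_i$ has almost invariant vectors in $L^2_0(Y)$, see \cite{KeSa,KM}. Consequently, for a unipotent one-parameter subgroup $v_t$ there is an $L^2$-Sobolev norm $\|\cdot\|_l$ such that $|\langle v_tf,f\rangle|\leq C(1+|t|)^{-c}\|f\|_l^2$ for smooth $f\in L_0^2(Y)$, see \cite{KM}.
\item\label{Moore} In a probability preserving action of a product of some of the $G_i$, an element of $A$ with non-trivial component in exactly those factors has the same invariant functions as the whole product. In an ergodic probability preserving action of $G_i$ on a space that is not a point, almost all stabilizers are discrete. These are consequences of Moore's theorem and Borel's density theorem, see \cite[Chapters 2, 3]{Zim}.
\end{enumerate}

The \emph{suspension} is the $G$-space $X=(G\times M)/\Gamma$, where $[g\gamma,x]=[g,\gamma x]$. Let $\mathcal D\subseteq G$ be a Borel fundamental domain consisting of elements that minimize $|g|$ in their coset. It identifies each fiber of $X\to Y$ with $M$. By \ref{LMR}, the logarithm of the $C^k$ norm of $g\in G$ on a fiber is an integrable function on $Y$. Hence Oseledets' theorem and Pesin theory apply to $G$-invariant probability measures on $X$, even when $Y$ is not compact, see \cite{BRHW,BRHWZd}. We use cocycle superrigidity in the following form, see \cite[Theorem 5.2.5]{Zim} and \cite{FM}.

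\begin{enumerate}[label=(L\arabic*),resume]
\item\label{ZCS} If $G_i$ has rank at least two and $d<n(G_i)$, then all fiberwise Lyapunov exponents of $A_i$ vanish, for every $G$-invariant probability measure on $X$.
\end{enumerate}

\subsection{The frame bundle}

Let $\F$ be the bundle of linear isomorphisms $q:\R^d\to T_xM$, and put $\ell(q)=\log\max(\|q\|,\|q^{-1}\|)$. We embed $M$ in some $\R^N$ and give $\F\subseteq\R^N\times\operatorname{Hom}(\R^d,\R^N)$ the Euclidean distance. The measure $\m_0$ on $\F$ given in coordinates by $|\det q|^{-d-1}dx\,dq$ is invariant under all diffeomorphisms of $M$. If $\nu$ is a $\Gamma$-invariant probability measure on $M$, integrating the Haar measures of the fibers against $\nu$ gives a $\Gamma$-invariant Radon measure $\m_\nu$. Both $\m_0$ and $\m_\nu$ give mass at most $Ce^{CR}$ to $\{\ell\leq R\}$.

\begin{lemma}\label{distortion}
There is $C_0\geq1$ with the following property. Let $R\geq\max(1,\log n)$, let $\gamma_1,\dots,\gamma_n$ have word length at most $R$, and suppose the frames $q_k=\gamma_k\cdots\gamma_1q_0$ satisfy $\ell(q_k)\leq R$ for $0\leq k\leq n$. Then $\gamma_n\cdots\gamma_1$ is $e^{C_0R}$-Lipschitz on the ball $B(q_0,e^{-C_0R})\subseteq\F$.
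\end{lemma}

\begin{proof}
In the charts $\exp\circ\, q_k$, each $\gamma_k$ is defined on a ball of radius $e^{-CR}$, fixes $0$, has derivative the identity at $0$, and has second derivative at most $e^{CR}$. By induction on $k$, on the ball of radius $e^{-(C+3)R}$ the first $k$ maps compose to a map with first derivative at most $(1+2e^{-3R})^k\leq2$ and second derivative at most $8ke^{CR}$. Leaving the charts costs a factor $e^{O(R)}$.
\end{proof}

Let $\hat X=(G\times\F)/\Gamma$ and $\hat\ell(z)=\inf\{|g|+\ell(q):z=[g,q]\}$. Then $|\hat\ell(gz)-\hat\ell(z)|\leq|g|$. A $\Gamma$-invariant Radon measure $\m$ on $\F$ induces a $G$-invariant Radon measure $\hat\m$ on $\hat X$.

\subsection{Random walks}

Let $p_i$ be the convolution square of a symmetric, bi-$K_i$-invariant probability measure on $G_i$ whose density is smooth, compactly supported, and positive at $e$. Let $T_i$ be the operator of averaging with respect to $p_i$, in any unitary representation. The $T_i$ commute and $0\leq T_i\leq1$. Put $T'=T_2\cdots T_r$ and $T=T_1T'$, and let $h_n$ be the position at time $n$ of the random walk with law $\prod p_i$.

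Each step changes $\hat\ell$ by a bounded amount. The Carne--Varopoulos bound \cite{Car} therefore gives, for $f\in L^2(\hat\m)$ supported in $\{\hat\ell\leq R\}$,
\begin{equation}\label{carne}
\|1_{\{\hat\ell>R+t\}}T^kf\|\leq Ce^{-ct^2/n}\|f\|\qquad(k\leq n).
\end{equation}

We also fix a finite symmetric generating set of $\Gamma$ containing $e$. We denote by $\omega_n$ the position of the simple random walk on $\Gamma$, and by $\PP$ its Markov operator.

\subsection{Some smooth ergodic theory}\label{ergodic theory}

Let $\mu$ be an ergodic $G$-invariant probability measure on $X$, and let $b\in A$ have non-trivial component in every factor, so that $b$ is ergodic. Denote by $F_x$ the stable Pesin manifold of $b$ in the fiber through $x$. The stable manifold of $b$ in $X$ is the saturation of $F_x$ by the subgroup of $G$ contracted by $b$.

By \cite[Section 3, Corollary 5.3]{LY} and \cite{BRHWZd}, there is a measurable partition $\xi$, whose atoms lie in stable manifolds, such that $b\xi$ refines $\xi$ and $H(b\xi\mid\xi)=h_\mu(b^{-1})=h_\mu(b)<\infty$. For a finite partition $\mathcal Q$ write
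\[
\mathcal Q_n=\bigvee_{k=0}^{n-1}b^{-k}\mathcal Q,\qquad \mathcal Q^-_n=\bigvee_{k=0}^{n-1}b^{k}\mathcal Q,\qquad \mathcal Q^\Z=\bigvee_{k\in\Z}b^k\mathcal Q.
\]

\begin{lemma}\label{entropy lemma}
For every $b$-invariant $\sigma$-algebra $\eta$ and every finite partition $\mathcal Q$,
\[
h_\mu(b,\mathcal Q\mid\eta)\leq\liminf_{n\to\infty}\tfrac1nH(\mathcal Q_n^-\mid\xi\vee\eta).
\]
\end{lemma}

\begin{proof}
Put $e(\eta)=H(b\xi\mid\xi\vee\eta)$, so that $H(b^n\xi\mid\xi\vee\eta)=ne(\eta)$. By the chain rule and martingale convergence, $\frac1nH(b^n\xi\mid\xi\vee\eta\vee\mathcal Q_n^-)\to e(\eta\vee\mathcal Q^\Z)$. Hence
\[
e(\eta)-e(\eta\vee\mathcal Q^\Z)\leq\liminf\tfrac1nH(\mathcal Q_n^-\mid\xi\vee\eta)\leq h_\mu(b,\mathcal Q\mid\eta).
\]
Letting $\mathcal Q$ increase, we get $e(\eta)-e(\eta')\leq h(\eta')-h(\eta)$ for invariant $\eta\subseteq\eta'$, where $h$ denotes the entropy of the factor. Equality holds for the trivial and the full $\sigma$-algebra. By additivity it holds for all pairs, so the two displayed inequalities are equalities.
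\end{proof}

\subsection{Normal forms}

Let $-w_1,\dots,-w_j$ be the negative fiberwise exponents of $b$, with multiplicity. Give the $i$th coordinate of $\R^j$ the weight $w_i$, and put $\Delta_t=\operatorname{diag}(e^{-w_it})$. A polynomial map of $\R^j$ is \emph{subresonant} if its $i$th component has weighted degree at most $w_i$ for each $i$. The subresonant diffeomorphisms form a Lie group containing the translations. It acts on the polynomials of weighted degree at most $\max w_i$ as a closed linear group, and we put $|\theta|=\log\max(\|\theta\|,\|\theta^{-1}\|)$ in this representation. Note that $|\Delta_t\theta\Delta_{-t}|\leq|\theta|+C$ for $t\geq0$.

By the normal form theorem for non-uniform contractions \cite{KaSa,Mel}, there are diffeomorphisms $\Psi_x:(\R^j,0)\to(F_x,x)$, measurable in $x$ and taking the coordinate subspaces of constant weight to the Oseledets subspaces at $x$, such that
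\[
\Psi_{b^nx}^{-1}\,b^n\,\Psi_x=\Delta_nR_n(x),
\]
where $R_n(x)$ is a polynomial map commuting with all $\Delta_t$. For each $\epsilon>0$ there is a measurable function $C_\epsilon$ with
\begin{equation}\label{resonant}
|R_n(x)|\leq\epsilon n+C_\epsilon(x)+C_\epsilon(b^nx)\qquad(n\geq0).
\end{equation}
Indeed, the jets at $x$ of functions on $F_x$ form a quotient of the bundle of jets on the fibers, so Oseledets' theorem applies to them. The weighted homogeneous polynomials of a given degree form an invariant subbundle. Filtering it by order of vanishing shows that it has a single exponent, the same as $\Delta_n$.

\begin{lemma}\label{equivariance}
There is a conull set such that the following holds for $x,x'$ in it. If $g\in G$ is such that $\{b^ngb^{-n}\}_{n\geq0}$ is bounded and $gx\in F_{x'}$, then $gF_x=F_{x'}$ and $\theta=\Psi_{x'}^{-1}g\Psi_x$ is subresonant.
\end{lemma}

\begin{proof}
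Along a typical orbit, bounded elements of $G$ act on the fibers with subexponential Lipschitz constants, so $gF_x=F_{x'}$. Fix a small $\epsilon$ and a compact set of measure greater than $1/2$ on which $C_\epsilon$ is bounded and $\Psi$ is continuous in a high $C^k$ topology. For infinitely many $n$ it contains both $b^nx$ and $b^nx'$. For these $n$, the maps $\theta_n=\Psi_{b^nx'}^{-1}(b^ngb^{-n})\Psi_{b^nx}$ satisfy $\theta_n(0)\to0$ and are $C^k$-bounded on a fixed ball. We have
\[
\theta=R_n(x')^{-1}(\Delta_{-n}\theta_n\Delta_n)R_n(x).
\]
The conjugation by $\Delta_n$ makes the Taylor remainder of $\theta_n$, and its Taylor terms that are not subresonant, exponentially small. By \eqref{resonant} they stay so after composing with the $R_n$. Thus $\theta$ is a locally uniform limit of subresonant maps, and these form a finite dimensional vector space.
\end{proof}

\section{Spectral gap on the frame bundle}\label{gap section}

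\begin{proposition}\label{gap}
Let $\m$ be any $\Gamma$-invariant Radon measure on $\F$. Then $T$ has norm less than $1$ on the orthogonal complement of the $G$-invariant vectors of $L^2(\hat\m)$. Moreover, there is $\vartheta<1$ such that $\|\PP^n-\Pi\|\leq\vartheta^n$ on $L^2(\m)$, where $\Pi$ is the projection onto the $\Gamma$-invariant vectors.
\end{proposition}

In this section functions are real valued, and $\langle\cdot,\cdot\rangle_y$ is the inner product of $L^2$ of the fiber of $\hat X$ over $y\in Y$. Multiplicative constants may depend on test functions. \emph{Constants in exponents do not.}

\subsection{Derivatives in a random unipotent direction}

Give $\mathfrak g_1=\operatorname{Lie}(G_1)$ a $K_1$-invariant norm. Let $\NN$ be a unit vector in the highest restricted root space, and $u_t=\exp(t\NN)$. By the Iwasawa decomposition, for $g\in G_1$ we can write
\[
\Ad(g^{-1})\NN=\rho_g\NN_g,\qquad\rho_g>0,\quad\NN_g\in\Ad(K_1)\NN.
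\]
Let $g$ be random with law $p_1^{*n}$. By bi-invariance, $\NN_g$ is uniformly distributed on $\Ad(K_1)\NN$, and $\log\rho_g$ is a sum of $n$ bounded, independent, identically distributed variables. Their mean is positive by Furstenberg's theorem, so
\begin{equation}\label{drift}
\E\min(1,\rho_g^{-1})\leq Ce^{-cn}.
\end{equation}

\begin{lemma}\label{directional}
For $\phi\in C_c^\infty(\hat X)$ and compact $B_0\subseteq\hat X$, we have
\[
\E\int_{B_0}|T'^ng\NN_g\phi|^2\,d\hat\m\leq Ce^{-cn}.
\]
\end{lemma}

\begin{proof}
Put $\phi_t=u_tg\NN_g\phi$ for $t\in[0,1]$. Choose a bounded $\mathcal D_0\subseteq\mathcal D$ and a compact $\F_0\subseteq\F$ such that $B=[\mathcal D_0\times\F_0]$ contains $\supp\phi$ and all the $u_tB_0$. As $u_t$ commutes with $T'$, it suffices to bound $\E\int_0^1\|1_BT'^n\phi_t\|^2dt$.

Let $\epsilon>0$, and let $C_1$ be a large constant independent of $\epsilon$. Partition $\F_0$ into $D\leq Ce^{C\epsilon n}$ Borel sets of diameter at most $e^{-C_1\epsilon n}$. This cuts each fiber of $B$ into $D$ cells. Let $\mathcal C$ be the operator that restricts to $B$ and averages over cells.

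\smallskip
\emph{Step 1: the averages over cells.} Fix $g$. Choose $\mathsf H\in\mathfrak g_1$, of norm independent of $g$, with $[\mathsf H,\NN_g]=\NN_g$. For $v_t=\exp(t\NN_g)$ we have the operator identity $t\,v_t\NN_g=\mathsf Hv_t-v_t\mathsf H$, as in the commutator method of \cite{FU}. Hence $|\langle v_t\NN_g\phi,\NN_g\phi\rangle|\leq C\min(1,|t|^{-1})$. Since $g^{-1}u_tg=v_{\rho_gt}$,
\[
\iint\langle\phi_t,\phi_{t'}\rangle^2\,dt\,dt'\leq C\min(1,\rho_g^{-1}).
\]
The functions $k_{t,t'}(y)=\langle\phi_t,\phi_{t'}\rangle_y$ on $Y$ are uniformly bounded and have mean $\langle\phi_t,\phi_{t'}\rangle$. By \ref{KS}, $T'$ has norm less than $1$ on $L^2_0(Y)$. Therefore
\begin{equation}\label{gram}
\iint\|T'^nk_{t,t'}\|^2_{L^2(Y)}\,dt\,dt'\leq C\min(1,\rho_g^{-1})+Ce^{-cn}.
\end{equation}
For $\beta\in L^2[0,1]$ of norm one, put $\phi_\beta=\int\beta(t)\phi_t\,dt$. Since $G$ acts unitarily between fibers, Jensen's inequality gives
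\[
\|T'^n\phi_\beta\|_y^2\leq\iint\beta(t)\beta(t')\,T'^nk_{t,t'}(y)\,dt\,dt'\leq\Big(\iint T'^nk_{t,t'}(y)^2\,dt\,dt'\Big)^{1/2}.
\]
By duality, the right side also bounds $\int_0^1\langle T'^n\phi_t,f\rangle_y^2\,dt$ for every unit vector $f$ on the fiber. Sum over the normalized indicator functions of the $D$ cells and integrate over $Y$. By \eqref{drift} and \eqref{gram},
\[
\E\int_0^1\|\mathcal CT'^n\phi_t\|^2dt\leq CDe^{-cn}.
\]
We now fix $\epsilon$ so small that this decays exponentially.

\smallskip
\emph{Step 2: the oscillation on cells.} Write $h_n=gg'$ with $g'\in G'$, and let $f(z)=(\NN_g\phi)(h_n^{-1}u_{-t}z)$. Then $T'^n\phi_t$ is the average of $f$ over $g'$, so it suffices to bound $\E\|1_Bf-\mathcal Cf\|^2$ uniformly in $t$. This is at most the expected integral over $z\in B$ of the average of $|f(z)-f(z')|^2$ over $z'$ in the cell of $z$. By symmetry, at the cost of a factor $2$, we need only consider pairs with $f(z)\neq0$.

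Let $z_0=z$, $z_1=u_{-t}z$, and let $z_1,\dots,z_{n+1}=h_n^{-1}z_1$ be the path of the reversed walk. It ends in $\supp\phi$. Call it \emph{bad} if $\hat\ell(z_k)>\epsilon n$ for some $k$. For a fixed compact set $B'$ and large $n$, the bad paths have total mass at most
\[
\sum_{k=0}^n\langle T^k1_{B'},1_{\{\hat\ell>\epsilon n\}}T^{n-k}1_{B'}\rangle\leq Cne^{-c\epsilon^2n},
\]
by \eqref{carne}. Since $f$ is uniformly bounded, their contribution is exponentially small.

If the path is not bad, write $z_k=[g_k,q_k]$ with $|g_k|+\ell(q_k)\leq2\epsilon n$, choosing the first and last representatives in $\mathcal D_0\times\F_0$. Then $q_k=\gamma_kq_{k-1}$, where $\gamma_k$ has word length at most $C\epsilon n$ by \ref{LMR}. If $C_1$ is large, Lemma \ref{distortion} shows that $\gamma_{n+1}\cdots\gamma_1$ maps the cell of $q_0$ into $B(q_{n+1},e^{-\epsilon n})$. Hence $|f(z)-f(z')|\leq Ce^{-\epsilon n}$, which finishes the proof.
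\end{proof}

\subsection{Proof of Proposition \ref{gap}}

Let $\phi\in C_c^\infty(\hat X)$ and $0\leq f\in C_c(\hat X)$. Let $\lambda_z$ be the linear form $\mathsf V\mapsto(T'^n\mathsf V\phi)(z)$ on $\mathfrak g_1$. We claim that
\begin{equation}\label{gradient}
\int\|\lambda_z\|\,T_1^nf(z)\,d\hat\m(z)\leq Ce^{-cn}.
\end{equation}
The orbit $\Ad(K_1)\NN$ spans $\mathfrak g_1$. So the functions $k\mapsto\lambda(\Ad(k)\NN)$, with $\|\lambda\|=1$, form a compact family of non-zero polynomial functions on the connected group $\Ad(K_1)$. By the Remez inequality, the event $|\lambda_z(\NN_g)|<\delta\|\lambda_z\|$ has probability at most $C\delta^{2\iota}$, for a fixed $\iota>0$. Splitting $T_1^nf(z)=\E f(gz)$ along this event and using Cauchy--Schwarz,
\[
\|\lambda_z\|\,T_1^nf(z)\leq\delta^{-1}\E\big[|\lambda_z(\NN_g)|f(gz)\big]+C\delta^\iota\|\lambda_z\|\big(T_1^nf^2(z)\big)^{1/2}.
\]
The first term has integral $\delta^{-1}\E\int|T'^ng\NN_g\phi|f\,d\hat\m\leq C\delta^{-1}e^{-cn}$, by Lemma \ref{directional}. The second has integral at most $C\delta^\iota$, because $T'$ is a contraction. Optimizing in $\delta$ proves \eqref{gradient}.

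Integrating along paths in $G_1$, we can write $(1-T_1)\phi$ as a finite sum $\sum\mathsf V_j\phi_j$, with $\mathsf V_j\in\mathfrak g_1$ and $\phi_j\in C_c^\infty(\hat X)$. Applying \eqref{gradient} to $\phi_j$ and $f=|\phi|$,
\[
\langle(1-T_1)T^n\phi,\phi\rangle=\sum_j\langle T'^n\mathsf V_j\phi_j,T_1^n\phi\rangle\leq Ce^{-cn}.
\]
The same holds for each $T_i$, and $1-T\leq\sum(1-T_i)$. Thus $\langle(1-T)T^n\phi,\phi\rangle\leq Ce^{-cn}$ for a dense set of $\phi$, with $c$ independent of $\phi$. So the spectrum of $T$ lies in $[0,e^{-c}]\cup\{1\}$. Vectors fixed by $T$ are $G$-invariant, and the first assertion follows.

The representation $L^2(\hat\m)$ is induced from $L^2(\m)$. If $\ker\Pi$ had almost invariant vectors, the representation induced from it would have almost invariant vectors and no invariant ones, contrary to the first assertion. As the generating set contains $e$, the second assertion follows.\qed

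\section{Proof of Theorem \ref{metric}}\label{metric section}

Under the hypothesis of Theorem \ref{metric}, the orthonormal frames of the measurable metric carry an invariant probability measure. So it is enough to prove the following.

\begin{proposition}\label{frames}
If $\Gamma$ preserves a probability measure on $\F$, then it preserves a smooth Riemannian metric on $M$.
\end{proposition}

\subsection{Invariant measures from zero exponents}

\begin{lemma}\label{zero exponents}
Let $\m$ be $\m_0$ or some $\m_\nu$. Suppose that $\ell(\omega_nq)/n\to0$ in probability for $q$ distributed in some set of finite positive $\m$ measure, or that $\hat\ell(h_nz)/n\to0$ in probability for $z$ distributed in some set of finite positive $\hat\m$ measure. Then $\Gamma$ preserves a probability measure absolutely continuous with respect to $\m$.
\end{lemma}

\begin{proof}
Let $B$ be the set. In the first case $\langle\PP^n1_{\{\ell\leq\epsilon n\}},1_B\rangle\to\m(B)$ for every $\epsilon>0$. If $\Pi=0$, this quantity is at most $C\vartheta^ne^{C\epsilon n}$, which is absurd for small $\epsilon$. So there is an invariant unit vector $f\in L^2(\m)$, and $f^2\m$ is the required measure. The second case is the same, with $T$ in place of $\PP$.
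\end{proof}

\subsection{An open set with bounded derivatives}

Let $\Omega\subseteq M$ be the union of all invariant open sets on which $\|D\gamma\|$ is bounded, uniformly in $\gamma\in\Gamma$.

\begin{lemma}\label{compactness}
Let $O\subseteq\F$ be an invariant open set of finite $\m_0$ measure, with projection $O_M\subseteq M$. Suppose that $\|q^{-1}q'\|$ is bounded over all $q,q'\in O$ lying in a common fiber. Then each $x\in O_M$ has an invariant open neighborhood with compact closure in $O_M$, and $O_M\subseteq\Omega$.
\end{lemma}

\begin{proof}
The function $v\mapsto\inf_{q\in O}|q^{-1}v|$ on $TO_M$ is invariant and upper semicontinuous, and it is comparable to the Riemannian norm over compact subsets of $O_M$. It defines an invariant length metric on $O_M$, infinite between components, that induces the usual topology. The projection of $\m_0|_O$ is a finite invariant measure with full support on $O_M$.

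Take $\delta$ such that the closed ball $\overline B(x,3\delta)$ of this metric is compact. The balls $B(\gamma x,\delta)$ all have the same positive measure, so a maximal $2\delta$-separated subset of $\Gamma x$ is finite. Hence $\Gamma B(x,\delta)$ lies in finitely many translates of $\overline B(x,3\delta)$. On this set the comparison of norms bounds all derivatives.
\end{proof}

\begin{lemma}\label{open}
Let $\hat\nu$ be an invariant probability measure on $\F$. Then $\Omega$ meets the support of the projection of $\hat\nu$ to $M$.
\end{lemma}

\begin{proof}
We may assume that $\hat\nu$ is ergodic. Choose a Lipschitz function $0\leq\psi\leq1$, supported in some $\{\ell\leq R_0\}$, with $\int\psi\,d\hat\nu>0.99$. We apply Proposition \ref{gap} to $\m_0$. Let $\Phi$ be an everywhere invariant representative of $\Pi\psi$, and let $W=\{\Phi\geq1/2\}$. This is an invariant set of finite $\m_0$ measure, for now possibly empty.

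\smallskip
\emph{Step 1: exponential tails.} Suppose generators change $\ell$ by at most $\ell_0$, and put $E_k=\{\ell>R_0+k\ell_0\}$. For every invariant $W'\subseteq W$,
\[
0=\langle\PP^k(\psi1_{W'}),1_{W'\cap E_k}\rangle\geq\tfrac12\m_0(W'\cap E_k)-\vartheta^k\m_0(W').
\]
So $\Pi1_{W\cap E_k}\leq2\vartheta^k$. The same argument, with Proposition \ref{gap} applied to $\hat\nu$, shows that $\hat\nu(E_k)$ decays exponentially. Hence there is $J\geq1$ such that, for large $n$,
\begin{equation}\label{tails}
\Pi1_{W\cap\{\ell>J\log n\}}\leq n^{-7},\qquad\hat\nu\{\ell>J\log n\}\leq n^{-7}.
\end{equation}

Call a frame $w$ \emph{$(n,t)$-regular} if
\[
\PP^n\psi(w)\geq t\quad\text{and}\quad\Pr\big(\ell(\omega_kw)\leq J\log n\text{ for }0\leq k\leq n\big)\geq1-n^{-2}.
\]
By \eqref{tails} and Markov's inequality, $\supp\hat\nu$ contains an $(n,0.9)$-regular frame for every large $n$.

Let $\mathcal B_n$ be the set of $w\in W$ that are not $(n+1,\Phi(w)-n^{-2})$-regular. The part of $\mathcal B_n$ where the first condition fails has exponentially small measure, by the spectral gap. The indicator function of the other part has $\Pi$-image at most $n^{-3}$, by \eqref{tails} and Markov's inequality. Using the gap again, we get that outside a set of exponentially small $\m_0$ measure,
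\begin{equation}\label{typical}
\PP^n1_{\mathcal B_n}\leq2n^{-2}\quad\text{and}\quad|\PP^n\psi-\Phi|\leq n^{-2}.
\end{equation}

\smallskip
\emph{Step 2: passing to the next scale.} Put $\kappa=JC_0+3$. Let $n$ be large, let $w$ be $(n,t)$-regular with $t\geq3/4$, and let $q$ be \emph{any} frame within $n^{-\kappa}$ of $w$. We claim that $\PP^n\psi(q)\geq t-2n^{-2}$, and that, with probability at least $1-3n^{-2}$, the frame $\omega_nq$ is within $(n+1)^{-\kappa}$ of an $(n+1,t-4n^{-2})$-regular frame.

By Lemma \ref{distortion}, with probability at least $1-n^{-2}$ the map $\omega_n$ is $n^{\kappa-3}$-Lipschitz on $B(w,2n^{-\kappa})$. So $\PP^n\psi\geq t-2n^{-2}$ on this whole ball. Since $\ell(w)\leq J\log n$, the $\m_0$ measure of $B(q,n^{-2\kappa})$ is at least a fixed negative power of $n$. Therefore this smaller ball contains a frame $w'$ satisfying \eqref{typical}. Then $\Phi(w')\geq t-3n^{-2}$, so $w'\in W$. With probability at least $1-2n^{-2}$ we have $\omega_nw'\in W\setminus\mathcal B_n$, and then $\omega_nw'$ is $(n+1,t-4n^{-2})$-regular. When the Lipschitz bound holds, its distance to $\omega_nq$ is at most $n^{-\kappa-3}\leq(n+1)^{-\kappa}$. This proves the claim.

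\smallskip
\emph{Step 3: conclusion.} Take $n_0$ large, an $(n_0,0.9)$-regular $w\in\supp\hat\nu$, and $B=B(w,n_0^{-\kappa})$. The losses in Step 2 are summable. Iterating it with the Markov property gives $\PP^{n_0+(n_0+1)+\dots+n}\psi\geq0.8$ on $B$, for all $n\geq n_0$. By the gap, $\PP^k\psi\to\Phi$ almost everywhere. So $\Phi\geq0.8$ almost everywhere on $O=\Gamma B$, and $\m_0(O)<\infty$.

For almost every pair $q,q'\in O$ in a common fiber, $\PP^k\psi$ is eventually greater than $1/2$ at both frames. So some $\gamma$ maps both into $\{\ell\leq R_0\}$, and $\|q^{-1}q'\|=\|(\gamma q)^{-1}\gamma q'\|\leq e^{2R_0}$. As $O$ is open, this holds for all such pairs, and Lemma \ref{compactness} applies.
\end{proof}

\subsection{Proof of Proposition \ref{frames}}

By Lemma \ref{open}, $\Omega\neq\emptyset$. We show that $\Omega=M$, following \cite{LM}. If $\Omega'$ is an invariant open set with bounded derivatives, then $O(\Omega')=\Gamma\{q\text{ over }\Omega':\ell(q)<1\}$ is relatively compact in $\F$, so Lemma \ref{compactness} applies to it. Hence $\Omega$ is an increasing union of invariant open sets $\Omega_j$ with compact closure in $\Omega$.

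Suppose $\Omega\neq M$. Since $M$ is connected, $\Omega\setminus\overline{\Omega_j}$ contains a non-empty $\Omega'$ as above. Normalize $\m_0|_{O(\Omega')}$ and push it to the compact bundle of full tangent flags. A limit as $j\to\infty$ is an invariant probability measure on flags whose projection $\nu$ to $M$ satisfies $\nu(\Omega)=0$.

Over this measure the derivative cocycle is triangular. The logarithms of the absolute values of its diagonal entries are bounded additive cocycles. They have zero drift on each ergodic component, because the walk is symmetric. So all Lyapunov exponents of $\omega_n$ vanish. Lemma \ref{zero exponents} gives an invariant probability measure on $\F$ lying over $M\setminus\Omega$, which contradicts Lemma \ref{open}.

Thus $\sup_\gamma\|D\gamma\|<\infty$. We finish by interpolation, as in \cite{FM2}. Let $a_k(n)\geq1$ be the largest $C^k$ norm of an element of word length at most $n$. In the chain rule, derivatives of top order are multiplied only by first derivatives, so $a_k(2n)\leq C_k(a_k(n)+a_{k-1}(n)^{k+1})$. Hence each $a_k$ grows polynomially.

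Let $\mathsf g$ be the metric of $M$ and $\mathsf g_n=\E\,\omega_n^*\mathsf g$. Proposition \ref{gap}, applied to the matrix entries of $q\mapsto1_{O(M)}(q)\,q^*\mathsf g$, shows that $\mathsf g_n$ converges exponentially fast in $L^2$ to an invariant tensor. As all $C^k$ norms of $\mathsf g_n$ grow polynomially, it converges in $C^\infty$. The limit is positive definite, since $\mathsf g_n\geq c\,\mathsf g$.\qed

\begin{corollary}\label{nonzero}
If $\Gamma$ preserves no smooth metric, then every ergodic $G$-invariant probability measure $\mu$ on $X$ has a non-zero fiberwise Lyapunov functional on $A$.
\end{corollary}

\begin{proof}
The measure $\mu$ is induced from an invariant probability measure $\nu$ on $M$. If all functionals vanish, then $G=KAK$ and the higher rank Oseledets theorem give $\hat\ell(h_nz)/n\to0$ in probability, on compact sets, for $\hat\m_\nu$. Apply Lemma \ref{zero exponents} and Proposition \ref{frames}.
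\end{proof}

\section{Transverse coordinates and equivariance}\label{transverse section}

\begin{assumption}\label{assumption}
In this section $\Gamma$ preserves a smooth positive volume, $\mu$ is a typical $G$-ergodic component of the induced volume on $X$, and $G_1$ has real rank one.
\end{assumption}

Fix $a\in A_1\setminus\{e\}$ and a regular element $s$ of $A\cap G'$. Let $U\leq G_1$ and $N'\leq G'$ be the subgroups contracted by $a$ and by $s$. Let $E_a$ be the sum of the fiberwise Oseledets spaces whose functionals satisfy $\lambda(s)=0$ and $\lambda(a)<0$.

Let $\zeta:X\to Z$ be the $G'$-ergodic decomposition of $\mu$. We take $Z$ to be a compact metric $G_1$-space on which $G'$ acts trivially, and $\zeta$ to be equivariant on a $G$-invariant conull set, see \cite[2.1.19 and Appendix B]{Zim}. The goal of the section is the following.

\begin{proposition}\label{dimension}
If $G'$ is not ergodic on $(X,\mu)$, then $\dim E_a\geq\dim U$.
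\end{proposition}

\subsection{Slow coordinates}

Put $b=as^L$, with $L$ a large integer. Among the roots and the fiberwise functionals, those negative at $b$ are then of two kinds. The \emph{fast} ones have $\lambda(s)<0$. The \emph{slow} ones have $\lambda(s)=0$ and $\lambda(a)<0$. At $b$, every fast functional is strictly less than every slow one.

We use the notation of Section \ref{ergodic theory} and the normal forms for this $b$. Its stable manifolds in $X$ are the sets $UN'F_x$. By absolute continuity, the conditional measures of the volume along the leaves $F_x$ are equivalent to Lebesgue measure, see \cite{LY,BRHWZd}. By the Hopf argument, the same is true for typical $\mu$, simultaneously for all $L$.

Let $\varpi:\R^j\to V$ be the projection onto the slow coordinates, so $\dim V=\dim E_a$. Let $\G$ be the group of subresonant diffeomorphisms of $V$, and $\G_0$ the stabilizer of $0$. Every subresonant diffeomorphism of $\R^j$ descends under $\varpi$ to an element of $\G$. Let $\Sigma$ be the Polish space of Lebesgue classes of measurable maps $V\to Z$. The groups $G$ and $\G$ act continuously on it by composition, on the left and on the right.

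\begin{lemma}\label{shape}
There is a measurable map $x\mapsto\sigma_x\in\Sigma$ such that $\zeta\circ\Psi_x=\sigma_x\circ\varpi$ Lebesgue almost everywhere, for $\mu$-a.e. $x$.
\end{lemma}

\begin{proof}
By the normal form, two points of $F_x$ with the same slow coordinates approach each other under $b$ at a fast rate. So they lie on one strong stable manifold of $b$, tangent to the fast Oseledets spaces. These spaces are exactly the ones contracted by $s$. By \cite[Lemma 4.7]{BRHWZd}, strong stable manifolds of commuting elements with the same tangent spaces coincide almost everywhere. So the two points lie on one stable manifold of $s$.

Since $\zeta$ is $s$-invariant, the Hopf argument shows that it is constant along these manifolds, on a conull set. That set has full Lebesgue measure in almost every $F_x$, and Fubini's theorem gives $\sigma_x$.
\end{proof}

By Lemma \ref{equivariance}, for $x,x'$ in a conull set and $g\in AUN'$,
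\begin{equation}\label{shape equivariance}
gx\in F_{x'}\quad\Longrightarrow\quad g\sigma_x=\sigma_{x'}\theta\ \text{ for some }\theta\in\G.
\end{equation}
When $x'=gx$, the element induced by $\Psi_{gx}^{-1}g\Psi_x$ is a cocycle $\mathsf c(g,x)\in\G_0$. Keeping the notation $\Delta_k,R_k$ for the induced maps of $V$, we have $\mathsf c(b^k,x)=\Delta_kR_k(x)$. All exponents of $s$ on $E_a$ vanish, so the proof of \eqref{resonant} gives
\begin{equation}\label{sublinear}
|\mathsf c(s^k,x)|/|k|\to0\quad\text{in probability, as }k\to\pm\infty.
\end{equation}

\subsection{The maps $\sigma_x$ carry little information about $G/\Gamma$}

Let $\Y$ be a finite partition of $Y$ whose boundary is a compact piecewise smooth hypersurface. We also regard it as a partition of $X$.

\begin{lemma}\label{information}
For every $\epsilon_0>0$ there is a countably generated $b$-invariant $\sigma$-algebra $\eta$ such that the orbit $\sigma_x\G_0$ is constant on the atoms of $\eta$, on a conull set, and
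\[
h_\mu(b,\Y\mid\eta)\geq h_{m_Y}(b,\Y)-\epsilon_0.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: construction of $\eta$.} By Kechris' theorem \cite{Kec}, there are a Borel set $\Sigma_0\subseteq\Sigma$ meeting every $\G_0$-orbit, and an identity neighborhood $\mathcal V\subseteq\G_0$, such that $\sigma\mathcal V\cap\Sigma_0=\{\sigma\}$ for all $\sigma\in\Sigma_0$. Let $\G_0(R)=\{\theta\in\G_0:|\theta|\leq R\}$. By packing,
\begin{equation}\label{packing}
\#\big(\Sigma_0\cap\sigma\G_0(R)\big)\leq e^{C(R+1)}\qquad(\sigma\in\Sigma).
\end{equation}
Choose measurably $\theta(x)\in\G_0$ with $\tau(x):=\sigma_x\theta(x)\in\Sigma_0$. For $k\geq0$,
\[
\tau(b^kx)=a^k\tau(x)\Delta_{-k}\cdot\big(\Delta_k\theta(x)^{-1}\Delta_{-k}\big)R_k(x)^{-1}\theta(b^kx).
\]
Fix $\epsilon>0$. By \eqref{resonant} there are a set $\Lambda$ with $\mu(\Lambda)>1-\epsilon$ and a number $R_\epsilon$ such that
\begin{equation}\label{jump}
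\tau(b^kx)\in a^k\tau(x)\Delta_{-k}\,\G_0(R_\epsilon+\epsilon k)\quad\text{whenever }x,b^kx\in\Lambda.
\end{equation}
Take $\Lambda'\subseteq\Lambda$ of very small positive measure. Let $\tau'$ equal $\tau$ on $\Lambda'$, and a new symbol elsewhere. Let $\eta$ be generated by the maps $\tau'\circ b^k$, $k\in\Z$. Almost every orbit visits $\Lambda'$, so $\sigma_x\G_0$ is constant on the atoms of $\eta$. Put $\mathcal T_n(x)=(\tau'(b^kx))_{0\leq k<n}$. Then $h_\mu(b,\Y\mid\eta)=\lim\frac1nH(\Y_n\mid\mathcal T_n)$.

Call $x$ \emph{$n$-good} if $x\in\Lambda$ and $b^kx\in\Lambda'$ for at most $2\mu(\Lambda')n$ values of $k\in[0,n)$. For $n$-good $x$ with $\tau(x)$ prescribed, \eqref{packing} and \eqref{jump} bound the number of possible values of $\mathcal T_n(x)$ by
\begin{equation}\label{names}
\sum_{i\leq2\mu(\Lambda')n}\binom ni e^{C(i(R_\epsilon+1)+\epsilon n)}\leq e^{C\epsilon n},
\end{equation}
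provided $\mu(\Lambda')$ is small enough. Here $C$ is independent of $\epsilon$.

\smallskip
\emph{Step 2: mixing in the base.} Let $v_t$ be a one-parameter root subgroup of $N'$. Put $v=s^{-k}v_ts^k$, where $t$ is uniform in $[0,1]$ and $k=C_2n$. Thus $v$ is uniform in a segment of length $e^{ck}$ of this subgroup. Let $x$ have law $\mu$ and be independent of $t$. Then $x'=vx$ has law $\mu$.

Convolve the indicator function of an atom of $\Y_n$ with a bump function on $G$ of radius $\delta$. This changes it by at most $Ce^{Cn}\delta$ in $L^1(Y)$, and the result has Sobolev norm at most $C\delta^{-l}$. There are at most $|\Y|^n$ atoms. Take $\delta$ exponentially small, at a large enough rate, and then take the integer $C_2$ large. By \ref{KS}, the expected total variation distance between the law of $\Y_n(x')$ given $x$ and the law of $\Y_n$ tends to zero. Hence
\begin{equation}\label{mixing}
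H(\Y_n(x')\mid x)\geq H(\Y_n)-o(n).
\end{equation}

\smallskip
\emph{Step 3: comparison.} Since $v$ acts trivially on $Z$, we have $\sigma_x=\sigma_{x'}\mathsf c(v,x)$, where
\[
\mathsf c(v,x)=\mathsf c(s^{-k},v_ts^kx)\,\mathsf c(v_t,s^kx)\,\mathsf c(s^k,x).
\]
By \eqref{sublinear}, $|\mathsf c(v,x)|/n\to0$ in probability. So for large $n$, with probability at least $1-2\epsilon$, the point $x'$ is $n$-good and $\tau(x')\in\tau(x)\G_0(\epsilon n)$. On this event, by \eqref{packing} and \eqref{names}, $\mathcal T_n(x')$ lies in a set of size $e^{C\epsilon n}$ determined by $x$. Conditioning also on $x$ and on whether the event occurs,
\[
H(\Y_n\mid\mathcal T_n)\geq H(\Y_n(x')\mid x)-\log2-C\epsilon n-2\epsilon n\log|\Y|.
\]
Together with \eqref{mixing}, this proves the lemma if $\epsilon$ is small.
\end{proof}

\subsection{Equivariance from entropy}

Consider the closed subgroup
\[
\mathcal H_x=\{(u,\theta)\in U\times\G:u\sigma_x=\sigma_x\theta\},
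\]
and let $U_x$ be its projection to $U$.

\begin{lemma}\label{onto}
For $\mu$-a.e. $x$ we have $U_x=U$.
\end{lemma}

\begin{proof}
Since $U_{bx}=aU_xa^{-1}$, we may suppose, to get a contradiction, that $U_x\neq U$ almost everywhere. Let $h_Y=h_{m_Y}(b)$, which is the logarithm of the Jacobian of conjugation by $b^{-1}$ on $UN'$. As $G_1$ has rank one, $a^{-1}$ acts on $U/[U,U]$ by a scalar $e^\alpha>1$. Choose $\Y$, and then $\eta$ from Lemma \ref{information}, so that $h_\mu(b,\Y\mid\eta)>h_Y-\alpha$.

Let $x,x'$ be typical points in one atom of $\xi\vee\eta$. Then $uvx\in F_{x'}$ for some $u\in U$ and $v\in N'$. By \eqref{shape equivariance}, $u\sigma_x\in\sigma_{x'}\G=\sigma_x\G$, so $u\in U_x$. Thus the conditional measure on the atom projects into $U_xN'y$, where $y\in Y$ is the image of $x$.

The group $U_x$ is the image of a second countable Lie group, and a proper connected subgroup of $U$ does not map onto $U/[U,U]$. So $U_x$ lies in countably many cosets of a connected subgroup $U'\supseteq[U,U]$ of codimension one. This subgroup is normalized by $a$, and conjugation by $b^{-1}$ has Jacobian $e^{h_Y-\alpha}$ on $U'N'$.

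Fix $\delta>0$. All but $\delta$ of the conditional measure lies over bounded pieces of finitely many $U'N'$-orbits. These are covered by $O_{x,\delta}(e^{n(h_Y-\alpha)})$ sets whose images under $b^{-k}$ have diameter less than $\delta$ for $0\leq k<n$. Such a set determines the $\Y_n^-$-name of its points, except at times when their orbits are within $\delta$ of $\partial\Y$. By dominated convergence,
\[
\limsup\tfrac1nH(\Y_n^-\mid\xi\vee\eta)\leq h_Y-\alpha+\big(\delta+m_Y(B(\partial\Y,\delta))\big)\log|\Y|.
\]
Letting $\delta\to0$ contradicts Lemma \ref{entropy lemma}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dimension}]
Fix a typical $x$. The Lie group $\mathcal H_x$ acts on $V$ and on $Z$, and $\sigma_x$ is equivariant almost everywhere. After a change on a null set, it is strictly equivariant on an invariant conull subset of $V$, see \cite[Proposition B.5]{Zim}. By \ref{Moore}, this subset contains a point $w$ such that $\sigma_x(w)$ has discrete stabilizer in $G_1$. The stabilizer of $w$ in $\mathcal H_x$ then has discrete image in $U$. By Lemma \ref{onto}, the orbit $\mathcal H_xw\subseteq V$ has dimension at least $\dim U$.
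\end{proof}

\section{Proof of Theorems \ref{main} and \ref{surfaces}}

Suppose that $\Gamma$ preserves a smooth positive volume and no smooth metric. Let $\mu$ be a typical ergodic component of the volume on $X$. By Corollary \ref{nonzero}, after renumbering, some fiberwise functional is non-zero on $A_1$. Simple groups of higher rank have $n(G_i)\geq3$, so under the hypothesis of either theorem \ref{ZCS} shows that $G_1$ has rank one. Thus Assumption \ref{assumption} holds, and we keep the notation of Section \ref{transverse section}.

\subsection{Proof of Theorem \ref{main}}

We show that $d\geq n(G_1)\geq n(G)$.

\smallskip
\emph{Case 1: $G'$ is ergodic.} Then $s$ is ergodic. Let $\mathsf L\leq\SL^\pm(d,\R)$ be the algebraic hull of the fiberwise derivative cocycle of $\langle s\rangle$. It is amenable, and the $s$-invariant measurable reductions to $\mathsf L$ of the bundle of frames of unit volume are permuted simply transitively by $N(\mathsf L)/\mathsf L$, see \cite[Section 9.2]{Zim}. Since $G_1$ commutes with $s$, it acts on these reductions through a measurable, hence continuous, homomorphism $\chi:G_1\to N(\mathsf L)/\mathsf L$.

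Suppose $\chi$ is trivial. As $\mathsf L$ fixes a probability measure on the full flags of $\R^d$, the group $G_1$ preserves a probability measure on the bundle of fiberwise flags that projects to $\mu$. On each ergodic component, the exponents of $a$ are the integrals of the diagonal cocycles. These integrals are homomorphisms $G_1\to\R$, so they vanish. This contradicts the choice of $G_1$.

Hence $\chi$ is non-trivial. By Levi's theorem, $\mathfrak g_1$ embeds in $\operatorname{Lie}(N(\mathsf L))\subseteq\mathfrak{sl}(d,\R)$, so $d\geq n(G_1)$.

\smallskip
\emph{Case 2: $G'$ is not ergodic.} Proposition \ref{dimension}, applied to $a$ and to $a^{-1}$, gives $d\geq2\dim U$. The following table shows that $2\dim U\geq n(G_1)$.
\[
\begin{array}{c|c|c}
\mathfrak g_1&\dim U&\text{dimension of a non-trivial representation}\\\hline
\mathfrak{sl}(2,\R)&1&2\\
\mathfrak{so}(k,1),\ k\geq3&k-1&k+1\\
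\mathfrak{su}(k,1),\ k\geq2&2k-1&2k+2\\
\mathfrak{sp}(k,1),\ k\geq2&4k-1&4k+4\\
\mathfrak f_4^{-20}&15&26
\end{array}
\]
This proves Theorem \ref{main}.\qed

\subsection{Proof of Theorem \ref{surfaces}}

Let $d=2$. In both cases above, $\mathfrak g_1=\mathfrak{sl}(2,\R)$. In Case 1, $\mathsf L$ is amenable and normalized by $\SL(2,\R)$, so $\mathsf L\subseteq\{\pm I\}$. In both cases, then, $s$ has zero fiberwise exponents, and $a$ has one of each sign. Let $F_x^\pm$ be the fiberwise stable curves of $a^{\pm1}s$, and let $U^\pm\leq G_1$ be the subgroups contracted by $a^{\pm1}$.

\smallskip
\emph{Case 1: $G'$ is ergodic.} There is an $s$-invariant measurable frame of unit area, defined up to sign. After a constant change of basis, $A_1$ acts on it through the positive diagonal matrices of $\SL(2,\R)$. Let $\Psi_x^\pm:\R\to F_x^\pm$ be the normal form parametrizations whose velocities at $0$ are the two frame vectors. By Lemma \ref{equivariance}, $A$ acts linearly in these parameters.

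For $\epsilon>0$, let $I_\epsilon(x)\subseteq\R^2$ be the set of all $\pm(t,t')$ such that $\Psi_x^+(t)=\Psi_x^-(t')$ and the two velocities at this point span an area of at least $\epsilon$. It is closed and discrete. The map $x\mapsto I_\epsilon(x)$ is measurable and $s$-invariant, hence almost everywhere constant. Its value is a discrete set invariant under the diagonal group, so it is contained in $\{0\}$. Thus, for almost every $x$, the curves $F_x^\pm$ cross transversely only at the parameters $(0,0)$.

Choose a compact Pesin set $\Lambda$ with $\mu(\Lambda)>3/4$ on which the frame is bounded. There is $k$ such that, among any $k+1$ points of $\Lambda$ in one fiber, there are two, $x$ and $x'$, whose local curves $F_{x'}^+$ and $F_x^-$ cross transversely. Take $2k$ distinct typical points on one curve $F^+$. For infinitely many $n$, more than $k$ of their images under $(as)^{-n}$ lie in $\Lambda$. Their mutual distances in the parameter of $F^+$ tend to infinity. For large $n$ we get a typical point $x$ such that $F_x^+$ and $F_x^-$ cross transversely at a non-zero parameter, a contradiction.

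\smallskip
\emph{Case 2: $G'$ is not ergodic.} Here all coordinates on $F_x^\pm$ are slow. By Lemma \ref{onto}, $\mathcal H_x$ contains a one-parameter subgroup $(u_t,\theta_t)$ with $u_t$ non-trivial. As in the proof of Proposition \ref{dimension}, almost no point of $V=\R$ is fixed by the flow $\theta_t$. So for $\mu$-a.e. $x$, and Lebesgue almost every $x'\in F_x^\pm$ near $x$,
\begin{equation}\label{sides}
\zeta(x')=u\,\zeta(x),\quad\text{where }u\in U^\pm\setminus\{e\}\text{ and }u\to e\text{ as }x'\to x.
\end{equation}
The two laminations $F^\pm$ are absolutely continuous. So on a small piece of a Pesin set in a fiber, area is equivalent to the restriction of a product measure, in the coordinates given by the local curves. By the Hopf argument, the typical component $\mu$ has positive volume.

Using \ref{Moore}, choose a small $\delta>0$ and such a piece $\Lambda$, of positive area, with two properties. First, for $x\in\Lambda$ no non-trivial element within $4\delta$ of $e$ fixes $\zeta(x)$. Second, \eqref{sides} holds along the local curves in $\Lambda$, with $u$ within $\delta$ of $e$. By Cauchy--Schwarz, the rectangles with all four corners in $\Lambda$ have positive measure. Going around a typical one gives
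\[
u_4^+u_3^-u_2^+u_1^-=e,\qquad u_i^\pm\in U^\pm\setminus\{e\}.
\]
Represent these by upper and lower triangular unipotent matrices, with small non-zero entries $t_i$. The top left entry of $u_3^-u_2^+u_1^-$ is $1+t_1t_2$, while that of $(u_4^+)^{-1}$ is $1$. This contradiction proves Theorem \ref{surfaces}.\qed

\section{Some consequences}

\begin{corollary}\label{growth}
Let $\Gamma\acts M$ be a smooth action on a closed connected manifold, not assumed to preserve any measure. Suppose that $\sup_x\|D_x\gamma\|$ grows subexponentially in the word length of $\gamma$. Then $\Gamma$ preserves a smooth Riemannian metric.
\end{corollary}

\begin{proof}
Apply Lemma \ref{zero exponents} to $\m_0$, and then Proposition \ref{frames}.
\end{proof}

\begin{corollary}
If $\Gamma$ is not cocompact, the actions in Theorems \ref{main} and \ref{surfaces} have finite image. For any $\Gamma$, the action in Theorem \ref{surfaces} has finite image unless the surface is the sphere or the projective plane.
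\end{corollary}

\begin{proof}
The image lies in a compact Lie group of isometries. By Margulis' theorems \cite{Mar}, a homomorphism from a non-cocompact $\Gamma$ to such a group has finite image, and every finite index subgroup of any $\Gamma$ has finite abelianization. The isometry groups of the other closed surfaces are virtually abelian.
\end{proof}

\begin{thebibliography}{BRHW23}

\bibitem[ABZ24]{ABZ} J. An, A. Brown and Z. Zhang, \emph{Zimmer's conjecture for non-split semisimple Lie groups}, arXiv:2411.13858.

\bibitem[AS26]{AS} C. Arosemena Serrato, \emph{Classification of higher rank codimension one actions}, arXiv:2611.36972.

\bibitem[BGL24]{BGL} U. Bader, T. Gelander and A. Levit, \emph{Spectral gap for products and a strong normal subgroup theorem}, preprint, 2024.

\bibitem[BFH22]{BFH} A. Brown, D. Fisher and S. Hurtado, \emph{Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)}, Ann. of Math. 196 (2022).

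\bibitem[BFH26]{BFH2} A. Brown, D. Fisher and S. Hurtado, \emph{Zimmer's conjecture for non-uniform lattices: escape of mass and growth of cocycles}, Geom. Funct. Anal. (2026).

\bibitem[BRHW22]{BRHW} A. Brown, F. Rodriguez Hertz and Z. Wang, \emph{Invariant measures and measurable projective factors for actions of higher-rank lattices on manifolds}, Ann. of Math. 196 (2022).

\bibitem[BRHW23]{BRHWZd} A. Brown, F. Rodriguez Hertz and Z. Wang, \emph{Smooth ergodic theory of $\Z^d$-actions}, J. Mod. Dyn. 19 (2023).

\bibitem[Car85]{Car} T. K. Carne, \emph{A transmutation formula for Markov chains}, Bull. Sci. Math. 109 (1985).

\bibitem[Fis11]{Fis} D. Fisher, \emph{Groups acting on manifolds: around the Zimmer program}, in Geometry, rigidity, and group actions, Univ. Chicago Press, 2011.

\bibitem[FM03]{FM} D. Fisher and G. Margulis, \emph{Local rigidity for cocycles}, Surv. Differ. Geom. 8 (2003).

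\bibitem[FM05]{FM2} D. Fisher and G. Margulis, \emph{Almost isometric actions, property (T), and local rigidity}, Invent. Math. 162 (2005).

\bibitem[FU12]{FU} G. Forni and C. Ulcigrai, \emph{Time-changes of horocycle flows}, J. Mod. Dyn. 6 (2012).

\bibitem[FH03]{FH} J. Franks and M. Handel, \emph{Area preserving group actions on surfaces}, Geom. Topol. 7 (2003); \emph{Distortion elements in group actions on surfaces}, Duke Math. J. 131 (2006).

\bibitem[KaS17]{KaSa} B. Kalinin and V. Sadovskaya, \emph{Normal forms for non-uniform contractions}, J. Mod. Dyn. 11 (2017).

\bibitem[KSp96]{KaSp} A. Katok and R. Spatzier, \emph{Invariant measures for higher-rank hyperbolic abelian actions}, Ergodic Theory Dynam. Systems 16 (1996).

\bibitem[Kec92]{Kec} A. Kechris, \emph{Countable sections for locally compact group actions}, Ergodic Theory Dynam. Systems 12 (1992).

\bibitem[KeS09]{KeSa} D. Kelmer and P. Sarnak, \emph{Strong spectral gaps for compact quotients of products of $\operatorname{PSL}(2,\R)$}, J. Eur. Math. Soc. 11 (2009).

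\bibitem[KM99]{KM} D. Kleinbock and G. Margulis, \emph{Logarithm laws for flows on homogeneous spaces}, Invent. Math. 138 (1999).

\bibitem[LY85]{LY} F. Ledrappier and L.-S. Young, \emph{The metric entropy of diffeomorphisms. I}, Ann. of Math. 122 (1985).

\bibitem[Lee]{Lee} H. Lee, \emph{Rigidity theorems for higher rank lattice actions}, arXiv preprint.

\bibitem[LM26]{LM} H. Lee and N. Miller, \emph{Groups with Property (T) and the Zimmer program}, arXiv:2612.17293.

\bibitem[LMR00]{LMR} A. Lubotzky, S. Mozes and M. S. Raghunathan, \emph{The word and Riemannian metrics on lattices of semisimple groups}, Publ. Math. IH\'ES 91 (2000).

\bibitem[MY26]{MY} S. Machado and Y. Yifrach, \emph{Local spectral gap and the Stuck--Zimmer conjecture}, arXiv:2609.39424.

\bibitem[Mar91]{Mar} G. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem[Mel19]{Mel} K. Melnick, \emph{Non-stationary smooth geometric structures for contracting measurable cocycles}, Ergodic Theory Dynam. Systems 39 (2019).

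\bibitem[Pol02]{Pol} L. Polterovich, \emph{Growth of maps, distortion in groups and symplectic geometry}, Invent. Math. 150 (2002).

\bibitem[SX91]{SX} P. Sarnak and X. Xue, \emph{Bounds for multiplicities of automorphic representations}, Duke Math. J. 64 (1991).

\bibitem[Sha00]{Sha} Y. Shalom, \emph{Rigidity of commensurators and irreducible lattices}, Invent. Math. 141 (2000).

\bibitem[Zim84]{Zim} R. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\bibitem[Zim87]{ZimICM} R. Zimmer, \emph{Actions of semisimple groups and discrete subgroups}, Proceedings of the ICM (Berkeley, 1986), Amer. Math. Soc., 1987.

\end{thebibliography}
\end{document}
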